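# Optimal testers for minor-closed properties, with and without a degree bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every minor-closed graph property can be tested with one-sided error using $O(\sqrt n)$ adjacency-list queries. For bounded-degree graphs this proves the conjecture of Benjamini, Schramm and Shapira, with no logarithmic factor and with polynomial dependence on all other parameters. The $O(\sqrt n)$ bound also holds with no degree bound, where it is optimal even for two-sided error. If the tester may sample random edges, we show that every minor-closed property of arbitrary graphs is testable with two-sided error and a constant number of queries.

## 1. Introduction

The input is a simple graph $G$ on $[n]$ with $m$ edges. In the *adjacency-list model*, an algorithm may ask for the degree of a vertex or for its $i$th neighbor. We call $G$ *$\varepsilon$-far* from a minor-closed property if more than $\varepsilon\max(n,m)$ edges must be deleted to obtain the property.

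A tester accepts graphs with the property and rejects $\varepsilon$-far graphs, each with probability at least $2/3$. It is *one-sided* if it never rejects a graph with the property. Throughout, $H$ is a graph with $h$ vertices and at least one edge.

Our normalization covers the usual threshold $\varepsilon dn$ for graphs of maximum degree $d$. Since $H$-minor-free graphs have at most $\mathrm{poly}(h)\,n$ edges, it also covers the threshold $\varepsilon n$, after dividing $\varepsilon$ by $\mathrm{poly}(h)$.

### Previous results

*Bounded degree.* Benjamini, Schramm and Shapira [BSS] proved that minor-closed properties have constant-query two-sided testers. The complexity is now known to be polynomial in $d/\varepsilon$ [KSS2]. They conjectured that one-sided testing takes about $\sqrt n$ queries. The conjecture is quoted with $O(\sqrt n)$ in [CGRSSS, KSS1] and with $\tilde O(\sqrt n)$ in [FLVW].

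Czumaj et al. [CGRSSS] proved an $\Omega(\sqrt n)$ one-sided lower bound whenever $H$ contains a cycle. They gave upper bounds of $\tilde O(\sqrt n)$ for cycles and $O(1)$ for forests. Fichtenberger et al. [FLVW] obtained $\tilde O(n^{2/3})$ for outerplanarity and related properties. The best general bound is $n^{1/2+o(1)}$, due to Kumar, Seshadhri and Stolman [KSS1]. More precisely, for small $\delta>0$ their bound is
$$dn^{1/2+O(\delta h^4)}+d\varepsilon^{-2\exp(2/\delta)/\delta}.$$

*Unbounded degree.* Cycle-freeness is testable with $\tilde O(\sqrt n)$ queries by a reduction to a form of bipartiteness [CGRSSS]. For bipartiteness itself, Fei and Rubinfeld [FR] recently obtained $O(\sqrt n\log n)$. Constant-query testers are known for monotone properties when the input is *promised* to be minor-free [CS, EN], and for subgraph-freeness under a promise of bounded expansion [HKMPV]. We know of no earlier sublinear tester for planarity of arbitrary graphs, even with two-sided error.

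### New results

**Theorem 1.** If $G$ is $\varepsilon$-far from $H$-minor-free, an $H$-minor can be found with probability at least $2/3$ using

- **(a)** $\mathrm{poly}(dh/\varepsilon)\sqrt n$ queries, if $G$ has maximum degree at most $d$;
- **(b)** $\mathrm{poly}(h/\varepsilon)\sqrt n+C(h,\varepsilon)$ queries, with no assumption on the degrees.

**Theorem 2.** If uniformly random edges can also be sampled, then $H$-minor-freeness of arbitrary graphs has a two-sided tester whose query complexity depends only on $h$ and $\varepsilon$. On graphs of arboricity at most $a$, edge samples are unnecessary, and the complexity depends only on $a,h,\varepsilon$.

Here $\mathrm{poly}$ hides only absolute constants. The term $C(h,\varepsilon)$ and the constants in Theorem 2 are large, and we do not prove polynomial bounds for them.

By the graph minor theorem [RS], a minor-closed property has a finite number $k$ of excluded minors. A graph that is $\varepsilon$-far from the property is $\varepsilon/k$-far from excluding one of them. So both theorems extend to all minor-closed properties.

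**Corollary 3.** Let $\mathcal P$ be a minor-closed property that contains all edgeless graphs but not all graphs. For fixed $\varepsilon\le1/2$, the query complexity of testing $\mathcal P$ in the adjacency-list model is $\Theta(\sqrt n)$, for both one-sided and two-sided error.

The lower bound is the standard one. A clique on $\lceil2\sqrt n\rceil$ random vertices, with all other vertices isolated, is $1/2$-far for large $n$. Distinguishing it from the edgeless graph takes $\Omega(\sqrt n)$ queries.

### Outline and conventions

As in [KSS1], we look for minors both by joining random walks and by searching locally. Section 2 shows that walks find a clique minor whenever there is a large set whose small subsets expand, however the walks behave outside that set. If no such set exists at any degree scale, then $G$ is close to a graph with small weak coloring numbers. Sections 3 and 4 show that this graph contains many small $H$-minors, and that they are easy to find. Section 5 combines these facts. Section 6 tests weak coloring numbers with constantly many queries.

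We assume $\varepsilon\le1/2$ and $n\ge3$. Degrees and volumes $\operatorname{vol}(S)=\sum_{x\in S}\deg x$ always refer to the input graph $G$. We write $\pi(x)=\deg x/2m$, and $\|\cdot\|$ denotes total variation distance.

The algorithms for Theorem 1 explore part of $G$ and output an $H$-minor of that part if it has one. So we need to analyze only far inputs, for which $m>\varepsilon n$. Expected query bounds become worst-case bounds by truncation and repetition.

We assume that $H$ has no isolated vertices. To justify this, search for $H$ with its isolated vertices removed. The witnesses we find have at most $n-h$ vertices, so the isolated vertices can be added back, unless $n$ is small enough to read all of $G$ within the stated bounds.

## 2. Finding a clique minor in an expanding set

Fix $\Delta>0$ and $0<\eta\le1$. Let $U_\Delta=\{x:1\le\deg x\le\Delta\}$. Call $X\subseteq U_\Delta$ *$(\eta,K)$-expanding* if every $S\subseteq X$ with $\operatorname{vol}(S)\le K\Delta$ has at least $\eta\operatorname{vol}(S)$ edges to $X\setminus S$.

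**Peeling.** Start with $X=U_\Delta$ and repeatedly remove a set $S$ that violates this condition. This partitions $U_\Delta$ into an expanding *core*, possibly empty, and *pieces* of volume at most $K\Delta$. At most $2\eta m$ edges join different parts.

**Proposition 4.** There are a number $K=K(\eta)=\mathrm{poly}(h\log n/\eta)$ and a procedure $\mathsf{Connect}(w,\Delta,\eta,B)$, making $\mathrm{poly}(h/\eta)(\sqrt B+\log^2n)$ queries, with the following property.

Let $X\subseteq U_\Delta$ be $(\eta,K)$-expanding, and let $Y\subseteq X$ consist of vertices of degree at least $m/B$. Then for all $w\in Y$ outside a set of $\pi$-measure at most $3\eta$, the procedure reveals a $K_h$-minor on at most $K$ vertices with probability at least $1/2$.

The procedure does not know $X$ or $Y$.

### 2.1 Two random-walk estimates

The first is a standard entropy inequality (see [BDKY]).

**Lemma 5.** Let $X_0,X_1,\dots$ be a stationary Markov chain with kernel $M$ on at most $n$ states. Then
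$$\mathbb E\,\|M^N(X_1,\cdot)-M^{N+1}(X_0,\cdot)\|^2\le \frac{\ln n}{2N}.$$

*Proof.* Write $\mathrm{Ent}$ for Shannon entropy. The conditional mutual informations
$$a_t=I(X_1;X_{t+1}\mid X_0)=\mathrm{Ent}(X_{t+1}\mid X_0)-\mathrm{Ent}(X_t\mid X_0)$$
are nonincreasing by data processing, and they sum to at most $\ln n$. Hence $a_N\le(\ln n)/N$. Also, $a_N$ is the expected relative entropy between the two distributions in the statement. Apply Pinsker's inequality. ∎

Define a kernel $P$ on the non-isolated vertices by $P(x,y)=1/(2\deg x)$ for each edge $xy$ of $G[U_\Delta]$, with the remaining probability on $P(x,x)$. It is reversible with respect to $\pi$, and a step costs $O(1)$ queries.

A *$T$-stride* is a walk of $P$ that stops with probability $1/T$ before each step. Its number of vertices, counted with multiplicity, has mean $T$ and second moment at most $2T^2$. Its Green function and endpoint kernel are
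$$g_T=\sum_{i\ge0}(1-1/T)^iP^i,\qquad Q_T=g_T/T.$$
The kernels $Q_T$ commute and are positive semidefinite on $L^2(\pi)$.

**Lemma 6.** Let $X$ be $(\eta,K)$-expanding, $w\in X$, $T\ge2$ and $K\ge2T^2$. Put $\Gamma=16/\eta^2$. Call $z\in X$ *heavy* if $Q_T(w,z)\ge2\deg z/(K\Delta)$. Then
$$\text{(i)}\ \sum_{z\text{ heavy}}Q_T(w,z)\le\frac{\Gamma(1+2\ln n)}T,\qquad
\text{(ii)}\ \sum_{z\in X}\frac{g_T(w,z)^2}{\deg z}\le\frac{3\Gamma^2}{\deg w}.$$

*Proof.* Let $f(z)=g_T(w,z)/\deg z=g_T(z,w)/\deg w$. Then $f$ is maximal at $w$, and $\sum_z f(z)\deg z=T$. A vertex of $X$ is heavy exactly when $f(z)\ge b_0:=2T/(K\Delta)$. We claim that
$$\operatorname{vol}\{z\in X:f(z)\ge b\}\le\Gamma/b\qquad(b\ge b_0).\tag{1}$$

Let $\varphi=\min((f-b/2)_+,\,b/2)$. Its support has volume at most $K\Delta$. Take the degree-weighted inner product of $\varphi$ with the identity $(I-(1-1/T)P)f=\mathbf 1_w/\deg w$. Since $\varphi$ is a nonnegative, nondecreasing, 1-Lipschitz function of $f$, this gives
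$$\tfrac14\sum_{xy\in E(G[U_\Delta])}(\varphi(x)-\varphi(y))^2\le\varphi(w)\le b/2.$$
Put $\Phi=\sum_{z\in X}\varphi(z)^2\deg z$. Expansion of the level sets of $\varphi^2$ in $X$, followed by Cauchy–Schwarz, gives
$$\eta\Phi\le\sum_{xy\in E(G[X])}|\varphi(x)^2-\varphi(y)^2|\le\sqrt{2b}\,\sqrt{2\Phi}.$$
So $\Phi\le4b/\eta^2$. As $\varphi=b/2$ wherever $f\ge b$, this proves (1).

For (i), list the heavy vertices $z_1,z_2,\dots$ by decreasing $f$, and let $v_i=\operatorname{vol}\{z_1,\dots,z_i\}$. By (1), $f(z_i)\le\Gamma/v_i$. Therefore
$$\sum_i g_T(w,z_i)\le\Gamma\sum_i\frac{\deg z_i}{v_i}\le\Gamma(1+\ln 2m).$$

For (ii), non-heavy vertices contribute at most $b_0T\le1/\deg w$. If some vertex is heavy, then so is $w$, and (1) gives $f(w)\le\Gamma/\deg w$. The heavy vertices then contribute at most $\int_0^{f(w)}2b\,(\Gamma/b)\,db\le2\Gamma^2/\deg w$. ∎

### 2.2 Proof of Proposition 4

Let $J$ be $K_h$ with every edge subdivided twice. It has at most $k=2h^2$ vertices and at most $k$ edges. Set
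$$\beta=\frac{\eta^2}{56},\quad \delta=\frac1{24k},\quad T_1=\Big\lceil\frac{4\Gamma(1+2\ln n)}\eta\Big\rceil,\quad N=\Big\lceil\frac{2\ln n}{\eta^2\beta^2}\Big\rceil,\quad T=NT_1,$$
$$p=\frac{\eta^4T^2}{6144\,\Gamma^2B},\qquad q=\Big\lceil\frac3\delta\Big(\frac1{\sqrt p}+\frac1\beta\Big)\Big\rceil.$$
A *trip* consists of $N$ consecutive $T_1$-strides followed by one $T$-stride.

> **Connect.** Run $\lceil16k/\eta\rceil$ independent $T_1$-strides from $w$. From the endpoint of each, run $hq$ independent trips. Abort if the number of steps exceeds eight times its expectation.

Since $qT=\mathrm{poly}(h/\eta)(\sqrt B+T)$, the query bound holds. For the analysis, put
$$\ell=\lceil2T/\beta\rceil,\qquad j=32\ell k^2,\qquad s_0=2\ell j^2,\qquad K=\lceil4\ell s_0/(\eta\beta\delta)\rceil.$$
Note that $K\ge\max(2T^2,2\ell k)$.

**Step 1: good starting vertices.** Let $M$ be a positive semidefinite Markov kernel that is reversible for $\pi$, and let $S=\{w\in Y:M(w,Y)<\eta\}$. Then
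$$\pi(S)^2\le\langle\mathbf 1_S,M\mathbf 1_S\rangle_\pi\le\eta\,\pi(S),$$
so $\pi(S)\le\eta$.

Write $Q=Q_{T_1}$. Apply this observation to $Q$ and to $Q^{N+1}Q_T$. Also apply Lemma 5 and Markov's inequality to $Q$. Outside a set of measure at most $3\eta$, every $w\in Y$ satisfies the following, where $\rho=Q^{N+1}(w,\cdot)$:

- $Q(w,Y)\ge\eta$ and $\rho Q_T(Y)\ge\eta$;
- for $x\sim Q(w,\cdot)$, we have $\|Q^N(x,\cdot)-\rho\|>\beta$ with probability at most $\eta/4$.

Fix such a $w$. Call $x\in Y$ a *terminal* if $\|Q^N(x,\cdot)-\rho\|\le\beta$ and $x$ is not heavy for $w$ and $T_1$. By Lemma 6(i), the terminals have $Q(w,\cdot)$-mass at least $\eta/2$.

Let $\mu$ be $Q(w,\cdot)$ conditioned on the terminals. Then $\mu(z)\le4\deg z/(\eta K\Delta)$. The kernel $P$ preserves this bound and keeps the walk in $U_\Delta$, so
$$\mu P^i(z)\le\frac4{\eta K}\qquad\text{for all }i,z.\tag{2}$$

**Step 2: strides meet often.** Let $\nu$ be the law of an entire $T$-stride started from $\rho$. We claim that every measure $\nu'\le\nu$ of total mass at least $1-7\beta$ satisfies
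$$(\nu'\times\nu')\{\text{the two strides share a vertex}\}\ge p.\tag{3}$$
The proof is a second-moment argument in the style of [LPS].

Let $L_z$ count visits to $z$, and set $u(z)=\int L_z\,d\nu$ and $u'(z)=\int L_z\,d\nu'$. Then $u$ has total mass $T$, and $u(Y)\ge\eta T$. By Cauchy–Schwarz,
$$u(Y)-u'(Y)\le\sqrt{7\beta\cdot2T^2}=\eta T/2.$$
Hence $Y'=\{z\in Y:u'(z)\ge\eta u(z)/4\}$ has $u'(Y')\ge\eta T/4$.

For strides $\omega,\omega'$, put $I=\sum_{z\in Y'}L_z(\omega)L_z(\omega')/\deg z$. Its first moment satisfies
$$\Sigma:=\iint I\,d\nu'd\nu'=\sum_{z\in Y'}\frac{u'(z)^2}{\deg z}\ge\frac{\eta^2T^2}{32m}.$$
The Markov property gives $\int L_zL_{z'}\,d\nu\le u(z)g_T(z,z')+u(z')g_T(z',z)$. By Lemma 6(ii) and the degree bound on $Y$,
$$\iint I^2\,d\nu'd\nu'\le4\sum_{z,z'\in Y'}\frac{u(z)^2g_T(z,z')^2}{\deg z\,\deg z'}\le12\Gamma^2\sum_{z\in Y'}\frac{u(z)^2}{(\deg z)^2}\le\frac{192\,\Gamma^2B}{\eta^2m}\,\Sigma.$$
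The measure of $\{I>0\}$ is at least $\Sigma^2/\iint I^2\,d\nu'd\nu'\ge p$, proving (3).

**Step 3: joining terminals while avoiding a given set.** An *experiment* consists of independent $x,y\sim\mu$ and $q$ trips from each. Fix a set $S$ with $|S|\le s_0$. We show that, with probability at least $1-3\delta$, the trips contain an $x$–$y$ path that has at most $2\ell$ vertices and avoids $S$.

Call a trip *admissible* if it avoids $S$ and has at most $\ell$ vertices, counted with multiplicity. A trip is too long with probability at most $\beta$. By (2), the first $\ell$ vertices of a trip from $x\sim\mu$ meet $S$ with probability at most $\beta\delta$. So, except with probability $2\delta$ over $x$ and $y$, a trip from either is admissible with probability at least $1-2\beta$. Fix such $x$ and $y$.

Let $\nu_x(\omega)$ be the probability that a trip from $x$ is admissible and has last stride $\omega$. Define $\nu_y$ likewise. Since $x$ and $y$ are terminals, $\nu_0=\min(\nu,\nu_x,\nu_y)$ has mass at least $1-6\beta$. In the analysis we may discard trips at random. We can thus arrange that only admissible trips are kept, and that their last strides follow any prescribed measure $\nu'\le\nu_0$ on both sides.

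Let $a(\omega)$ be the $\nu_0$-mass of the strides that meet $\omega$. If $\nu_0\{a\ge\sqrt p\}\ge\beta$, then two kept strides from opposite sides meet, except with probability $e^{-q\beta}+e^{-q\sqrt p}\le\delta$.

Otherwise, let $\nu'$ be the restriction of $\nu_0$ to $\{a<\sqrt p\}$. By (3), the number of meeting pairs has mean $q^2p'$ for some $p'\ge p$. Its variance is at most $q^2p'+2q^3p'\sqrt p$. By Chebyshev's inequality, it is zero with probability at most
$$\frac1{q^2p}+\frac2{q\sqrt p}\le\delta.$$
Two admissible trips that meet contain the required path.

**Step 4: making the path diffuse.** We define $j$ rules for selecting a path from an experiment. Start with $S_1=\emptyset$. Rule $i$ selects a path as in Step 3 that avoids $S_i$, if there is one. Obtain $S_{i+1}$ by adding to $S_i$ all vertices that rule $i$ uses with probability greater than $1/j$. There are at most $2\ell j$ such vertices, so $|S_i|\le s_0$ throughout.

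Now apply a uniformly random rule. It fails with probability at most $3\delta$. Each vertex exceeds the threshold for at most one rule, because later rules avoid it. So each vertex lies on the selected path with probability at most $2/j$. Paths selected from two independent experiments therefore intersect with probability at most $4\ell/j$.

**Step 5: the minor.** Except with probability $1/8$, at least $k$ of the initial strides end at terminals. These terminals are independent samples from $\mu$. Assign them to the vertices of $J$. For each edge of $J$, apply Step 4 to its two terminals, using a separate batch of trips.

Vertex-disjoint edges of $J$ have independent experiments. So, except with probability $3\delta k+4\ell k^2/j=1/4$, all the paths exist and vertex-disjoint edges receive disjoint paths.

As in [BLR], intersections between the paths of adjacent edges are harmless. For a vertex $v$ of $K_h$, let $C_v$ be the union of the paths for the edges of $J$ at $v$. The sets $C_v$ are connected and pairwise disjoint. The path for the middle edge between $u$ and $v$ joins $C_u$ to $C_v$. It avoids every other set $C_{v'}$ and every other middle path. This gives a $K_h$-minor on at most $2\ell k\le K$ vertices.

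The procedure aborts with probability at most $1/8$, so it succeeds with probability at least $1/2$. ∎

## 3. Weak reachability and small minors

Let $F$ be a graph with a linear order on its vertices. Let $A_R^F(x)$ be the set of vertices $v$ for which $F$ has an $x$–$v$ path of length at most $R$ whose largest vertex is $v$. We allow $R=\infty$. The *weak coloring number* [KY] of the ordered graph is
$$\operatorname{wcol}_R(F)=\max_x|A^F_R(x)|.$$
It does not increase on passing to a subgraph.

A *round* deletes at most one vertex from each component of a graph. The *treedepth* is the least number of rounds needed to delete all vertices. We use three standard facts about a graph of treedepth at most $D$:

- It has an *elimination forest*: a rooted forest on its vertices, with at most $D$ levels, in which the ends of every edge of the graph are ancestor and descendant. Every connected subgraph has a vertex that is an ancestor of all its other vertices.
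- Ordering ancestors above descendants gives $\operatorname{wcol}_\infty\le D$.
- Every path has fewer than $2^D$ vertices.

The next lemma is the familiar random ball-carving argument.

**Lemma 7.** Let $0<\alpha\le1$ and $\rho(\alpha)=\lceil(2/\alpha)\ln(4W/\alpha)\rceil$. If $\operatorname{wcol}_{\rho(\alpha)}(F)\le W$, then $V(F)$ has a partition into *clusters*, each inducing a connected graph of radius at most $\rho(\alpha)$, with at most $\alpha|E(F)|$ edges between clusters.

*Proof.* Write $\rho=\rho(\alpha)$. Give each vertex $v$ an independent integer $\rho_v\ge0$ with $\Pr[\rho_v\ge i]=(1-\alpha/2)^i$. Repeatedly take the largest remaining vertex $v$ and remove its ball of radius $\min(\rho_v,\rho)$ in the remaining graph, growing the ball one layer at a time.

Consider the first moment at which an end of the edge $xy$ enters a ball. The edge is cut only if the ball stops at that moment. At a radius below $\rho$, this has conditional probability $\alpha/2$. A stop at radius $\rho$ requires some $v\in A_\rho^F(x)\cup A_\rho^F(y)$ with $\rho_v\ge\rho$. That has probability at most $2We^{-\alpha\rho/2}\le\alpha/2$. ∎

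The proof of the next lemma adapts the layering inductions of Dvořák [D] and Hodor et al. [HLMR]. It excludes only *small* clique minors, which is essential for our application.

**Lemma 8.** For every $h\ge2$ there is $c\ge1$ such that the following holds. Let $W\ge3$, $0<\alpha\le1/2$, and
$$r=r(W,\alpha):=\lceil(\alpha^{-1}\ln W)^c\rceil.$$
Suppose $\operatorname{wcol}_r(F)\le W$, and no subgraph of $F$ with at most $r$ edges has a $K_h$-minor. Then deleting at most $\alpha|E(F)|$ edges makes the treedepth at most $r$.

*Proof.* Define
$$\alpha_0=\alpha,\qquad\rho_k=\rho(\alpha_k/2),\qquad\alpha_{k+1}=\frac{\alpha_k}{2\rho_k},$$
$$D_{h-1}=0,\qquad D_k=k\rho_k+1+\rho_kD_{k+1}.$$
Let $\rho_*=\rho_{h-1}$. For fixed $h$, all the $\rho_k$ and $D_k$ are polynomially bounded in $\alpha^{-1}\ln W\ge2$. Choose $c$ so that $r\ge D_0$ and $r\ge h^2(2\rho_*+1)$.

A *$k$-frame* is a list of $k$ disjoint, pairwise adjacent vertex sets, each inducing a connected subgraph of $F$ of radius at most $2\rho_*$. A set disjoint from the frame is *full* if it is adjacent in $F$ to every set of the frame. We prove the following by downward induction on $k\le h-1$.

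> Let $C$ be disjoint from a $k$-frame. After deleting at most an $\alpha_k$ fraction of the edges of $F[C]$, there is a sequence of $D_k$ rounds that leaves no full component.

Such a sequence also works when restricted to a subgraph, since subsets of non-full sets are non-full. For $k=0$ every component is full, so that case is the lemma.

Apply Lemma 7 to $F[C]$ with parameter $\alpha_k/2$, and delete the edges between clusters. Suppose first that $k=h-1$. A full cluster together with the frame would be a $K_h$-minor whose branch sets have radius at most $2\rho_*$. Keeping $h-1$ paths from the center of each branch set gives such a minor with at most $h^2(2\rho_*+1)$ edges. So no cluster is full.

Now let $k<h-1$. We treat the full clusters in parallel. In a full cluster $Y$, join the center by shortest paths to a neighbor of each frame set. The center and these paths form a set $N_0$ of at most $k\rho_k+1$ vertices. Let $N_i$ be the set of vertices within distance $i$ of $N_0$ in $F[Y]$. Then $N_{\rho_k}=Y$, and each $N_i$ extends the frame to a $(k+1)$-frame.

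For every $0\le i<\rho_k$, apply the induction hypothesis to $Y\setminus N_i$ and this extended frame, and delete the edges it specifies. The total fraction deleted is at most $\alpha_k/2+\rho_k\alpha_{k+1}=\alpha_k$.

Spend $k\rho_k+1$ rounds deleting $N_0$. Suppose that all full components inside $Y$ avoid $N_i$. Apply to them the $D_{k+1}$ rounds obtained for $Y\setminus N_i$. A component that is still full for the original frame is then not adjacent in $F$ to $N_i$, so it avoids $N_{i+1}$. After $\rho_k$ such phases, no full component remains. ∎

**Corollary 9.** Let $r=r(W,\alpha)$, $r'=r(r,\alpha)$ and $s=s(W,\alpha):=\max(r,h^22^{r'})$. Suppose $G'\subseteq G$ has $\operatorname{wcol}_r(G')\le W$, and more than $3\alpha m$ edges must be deleted to make $G'$ $H$-minor-free. Then $G'$ has at least $\alpha m/s$ edge-disjoint subgraphs, each with at most $s$ edges and an $H$-minor.

*Proof.* Otherwise, delete the edges of a maximal such family, at most $\alpha m$ in all. Lemma 8 now applies and gives treedepth at most $r$. Apply it again, using the elimination order, to get treedepth at most $r'$.

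At most $3\alpha m$ edges have been deleted, so an $H$-minor remains. Each of its branch sets can be reduced to a union of at most $h-1$ paths, each with fewer than $2^{r'}$ vertices. The result has at most $s$ edges, contradicting maximality. ∎

## 4. Finding small minors

From now on, unless stated otherwise, weak coloring numbers refer to the *degree order*. It sorts vertices by their degree in $G$ and breaks ties by label.

Suppose we can draw *seeds* from a distribution that gives each non-isolated vertex probability at least $\kappa/m$, where $0<\kappa\le1$.

> **Explore$(s)$.** Repeat $2s$ times: with probability $1/2$, draw a seed. Otherwise, choose a uniformly random vertex among those seen so far and reveal a uniformly random edge at it, doing nothing if this is impossible.

The next lemma is a quantitative relative of results in [CS, HKMPV].

**Lemma 10.** Let $G'\subseteq G$ have $\operatorname{wcol}_s(G')\le W$. Suppose $G'$ contains at least $\gamma m$ edge-disjoint subgraphs, each with at most $s$ edges and an $H$-minor. Then $\mathsf{Explore}(s)$, run in $G$, reveals an $H$-minor with probability at least $(\kappa\gamma/(2sW))^{O(s^2)}$.

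*Proof.* We may assume that the subgraphs have no isolated vertices.

*Making the family uniform.* Put $D=4W/\gamma$. At most $2m/D$ vertices have degree above $D$, and each has at most $W$ larger neighbors in $G'$. After discarding at most $\gamma m/2$ subgraphs, we may therefore assume that the smaller end of every edge in the family has degree at most $D$.

Label the vertices of each subgraph $1,2,\dots$ in increasing order. At most $(2s)^{2s}$ labeled graphs arise. Keep the copies of the most frequent one, $F$, and view them as order-preserving embeddings $\phi:F\to G'$.

Color $V(G)$ randomly with the vertices of $F$, as in color coding [AYZ]. Keep the embeddings in which every $\phi(a)$ has color $a$. For some coloring, at least $2\gamma_1m$ embeddings remain, where $\gamma_1=\gamma(2s)^{-4s}/4$.

Let $F_a$ be the component of $a$ in $F[\{1,\dots,a\}]$. The components of $F_a-a$ have the form $F_b$; call these vertices $b$ the *children* of $a$. This defines an elimination forest of $F$. Let $t$ be its number of roots, and let $c_a$ be the number of children of $a$.

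The *chain* $\phi^a$ is the restriction of $\phi$ to $a$ and its ancestors. The images of these ancestors lie in $A_s^{G'}(\phi(a))$. So each vertex of $G$ is the lowest vertex of at most $W^{2s}$ chains.

Put $\theta=\gamma_1W^{-2s}/2$. While some chain with lowest vertex $x$ occurs in at least one but fewer than $\theta\deg x$ embeddings, discard those embeddings. This discards at most $\gamma_1m$ in total. Let $\mathcal M$ be the remaining family, and let $N(\xi)$ count its members with chain $\xi$. Then $|\mathcal M|\ge\gamma_1m$, and for $\phi\in\mathcal M$,
$$\theta\deg\phi(a)\le N(\phi^a)\le\deg\phi(a).$$
The upper bound follows from edge-disjointness.

*Counting embeddings.* Build a random map $\psi$ from the roots downward. Given the chain of the parent of $a$, choose its extension $\psi^a$ with probability proportional to $N(\psi^a)$. Every outcome is an embedding of $F$: the colors make it injective, and every edge lies within a chain. Moreover,
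$$\Pr[\psi]=|\mathcal M|^{-t}\prod_aN(\psi^a)^{1-c_a}.$$

Call $a$ *low* if it has a larger neighbor in $F$, and *high* otherwise. A low vertex has $\deg\psi(a)\le D$, and a high vertex has $c_a\ge1$. Put
$$w(\psi)=m^{-t}\prod_{a\text{ high}}(\deg\psi(a))^{1-c_a}.$$
Then $\Pr[\psi]\le\gamma_1^{-s}(D/\theta)^{2s}w(\psi)$. Summing over the possible outcomes gives
$$\sum_\psi w(\psi)\ge\gamma_1^s(\theta/D)^{2s}.\tag{4}$$

*A schedule for revealing $F$.* To traverse $F_a$ from a low vertex $z\in F_a$, proceed recursively as follows.

1. If $z\ne a$, traverse the graph $F_b$ of the child $b$ with $z\in F_b$. Then step to $a$ from a neighbor in $F_b$. That neighbor is low.
2. For each remaining child $b$, step from $a$ to a neighbor in $F_b$, which is low, and traverse $F_b$ from there.

Traverse each component of $F$ in this way, starting from a low seed. Then reveal every remaining edge from its smaller end. The schedule has at most $2s$ steps, and each high vertex $a$ is the source of exactly $c_a-1$ of them.

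$\mathsf{Explore}$ draws a prescribed seed with probability at least $\kappa/2m$. It reveals a prescribed edge from a seen vertex $x$ with probability at least $1/(4s\deg x)$. So it follows the image of the schedule under $\psi$ with probability at least $\kappa^s(4s)^{-2s}D^{-s}w(\psi)$. These events are disjoint for distinct $\psi$. Sum them and use (4). ∎

## 5. Proof of Theorem 1

### Part (a)

Let $\lambda=dh/\varepsilon$. Rejection sampling draws from $\pi$ with $O(d/\varepsilon)$ expected queries. We choose $\eta\ge1/\mathrm{poly}(\lambda)$ below.

Peel $U_d$ with parameters $\eta$ and $K(\eta)$, and let $X$ be the core. If $\pi(X)\ge4\eta$, apply Proposition 4 with $Y=X$. Then $O(1/\eta)$ calls to $\mathsf{Connect}(w,d,\eta,dn)$ with $w\sim\pi$ find a minor, using $\mathrm{poly}(\lambda)\sqrt n$ queries.

Otherwise, delete the edges between parts and the edges at $X$, at most $10\eta m$ in all. Every remaining component has volume at most $M=dK(\eta)$. We now delete further edges to obtain a graph $G'$ with two properties:

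- at most $\varepsilon m/2$ edges have been deleted in total;
- from any vertex, its component in $G'$ can be revealed with probability at least $1/2$ using $\mathrm{poly}(\lambda)\sqrt n$ queries.

*Case 1: $\lambda^2\le\ln n$.* Take $\eta=\varepsilon/40$, so that $M=\mathrm{poly}(\log n)$. Apply Lemma 7 with $W=M$ and $\alpha=\varepsilon/4$. The components now have diameter $O(\varepsilon^{-1}\ln\ln n)$. Breadth-first search in $G$ to this depth costs $\exp(O(\sqrt{\ln n}\,(\ln\ln n)^2))=O(\sqrt n)$ queries.

*Case 2: $\lambda^2>\ln n$.* Take $\tau=\lceil5000\,\varepsilon^{-2}\ln n\rceil$ and $\eta=\varepsilon/(160\tau)$. Both $\tau$ and $M$ are $\mathrm{poly}(\lambda)$. Let $X_0,X_1,\dots$ be the stationary chain of $P$ with $\Delta=d$. Lemma 5 gives
$$\mathbb E\|P^\tau(X_1,\cdot)-P^{\tau+1}(X_0,\cdot)\|\le\varepsilon/100.$$
The chain stays in place with probability $1/2$. So the same expectation with $X_0$ in place of $X_1$ is at most $2\varepsilon/100$. A step crosses each edge with probability $1/2m$, and the triangle inequality yields
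$$\sum_{xy\in E(G)}\|P^\tau(x,\cdot)-P^\tau(y,\cdot)\|\le6\varepsilon m/100.$$

By correlated sampling [KT], any finite family of distributions on a finite set can be coupled so that each pair disagrees with probability at most twice its total variation distance. Choose labels $c(x)\sim P^\tau(x,\cdot)$ in this way. Delete the edges whose ends have different labels, at most $\varepsilon m/8$ in expectation.

Put $\sigma=\varepsilon/(32M)$. Also delete the edges at every $x$ with $P^\tau(x,c(x))<\sigma$. Within $\tau$ steps, the stationary walk uses one of the first $10\eta m$ deleted edges with probability at most $5\eta\tau$. Otherwise it stays in a component with at most $M$ vertices. Hence
$$\Pr[P^\tau(X_0,X_\tau)<\sigma]\le5\eta\tau+M\sigma=\varepsilon/16.$$
This deletion therefore also costs at most $\varepsilon m/8$ edges in expectation. Fix labels for which the two deletions together cost at most $\varepsilon m/4$.

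Distinct vertices $x,y$ in one component share a label $c$, so
$$P^{2\tau}(x,y)\ge P^\tau(x,c)P^\tau(c,y)\ge\sigma^2/d.$$
Thus $\mathrm{poly}(\lambda)$ walks from $x$ reach every vertex of its component with probability at least $1/2$. We then read the adjacency lists of all vertices reached.

*Conclusion.* Let $H_i$ be a component of $H$. The components of $G'$ with an $H_i$-minor contain more than $\varepsilon m/2$ edges, since deleting those edges destroys all $H$-minors. So they have $\pi$-measure above $\varepsilon/2$.

If $n\le2hM/\varepsilon^2$, we can afford to read all of $G$. Otherwise any $h$ components have total measure at most $\varepsilon/4$. Revealing the components of $O(h/\varepsilon)$ samples from $\pi$ then finds the $H_i$ in distinct components with probability at least $2/3$. ∎

### Part (b)

We use two known algorithms. Since $m\ge\varepsilon n$, Feige's algorithm [F] finds $\hat m\in[m/4,m]$ with probability $0.99$ using $\mathrm{poly}(1/\varepsilon)\sqrt n$ queries. Given such an estimate, an exactly uniform edge, and hence a sample from $\pi$, costs $O(n/\sqrt m)$ expected queries [ENT].

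Let $\alpha=\varepsilon/40$, $d_0=\alpha\hat m/n$ and $\Lambda=\lceil\log_2(n/d_0)\rceil+1$. With $L\ge2$ to be chosen, define for $1\le j\le\Lambda$
$$d_j=2^{j-1}Ld_0,\qquad V_j=\{x:d_{j-1}<\deg x\le d_j\},\qquad B_j=4\hat m/d_{j-1}.$$
Put $\eta_1=\alpha$, and $\eta_j=\alpha/\Lambda$ for $j\ge2$. Then $\sum_j\eta_j\le2\alpha$.

**First phase.** Draw $O(1/\alpha)$ vertices $w\sim\pi$. For each of them and each $j$, run $\mathsf{Connect}(w,d_j,\eta_j,B_j)$.

We have $B_1=4n/\alpha$, and $B_j\le4n/(\alpha L)$ for $j\ge2$. Choose $L=\mathrm{poly}(h\Lambda/\varepsilon)$ large enough that $\sqrt L$ cancels the factor $\Lambda\cdot\mathrm{poly}(h/\eta_j)$ in the cost of the calls with $j\ge2$. The phase then costs
$$\mathrm{poly}(h/\varepsilon)\sqrt n+\mathrm{poly}(h\log n/\varepsilon)=\mathrm{poly}(h/\varepsilon)\sqrt n.$$

For the analysis, peel each $U_{d_j}$ with parameters $\eta_j$ and $K(\eta_j)$. Let $X_j$ be the core, and let $Y_j=X_j\cap V_j$. The exceptional sets of Proposition 4 have total measure at most $6\alpha$. So if $\pi(\bigcup_jY_j)\ge7\alpha$, the first phase succeeds with probability at least $0.9$.

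**Second phase.** Suppose instead that $\pi(\bigcup_jY_j)<7\alpha$. Form $G'$ by deleting

- the edges at $\bigcup_jY_j$;
- the edges between different parts of each peeling;
- the edges at vertices of degree at most $d_0$.

This deletes at most $(14+4+1)\alpha m<\varepsilon m/2$ edges.

Let $v\in A_\infty^{G'}(x)\cap V_j$ with $v\ne x$. The witnessing path lies in $U_{d_j}$, and therefore in one part of the $j$th peeling. That part is not the core, because the vertices of $Y_j$ are isolated in $G'$. So it is the piece containing $x$. This piece has at most $K(\eta_j)d_j/d_{j-1}\le LK(\eta_j)$ vertices of $V_j$. Summing over $j$ gives
$$\operatorname{wcol}_\infty(G')\le W:=1+L\sum_jK(\eta_j)=\mathrm{poly}(h\log n/\varepsilon).$$

Apply Corollary 9 with parameter $\varepsilon/6$. For fixed $h$ and $\varepsilon$, its parameters satisfy
$$r=(\log\log n)^{O(1)},\qquad r'=(\log\log\log n)^{O(1)},\qquad s=(\log n)^{o(1)}.$$
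Uniform vertices are seeds with $\kappa=\varepsilon$. By Lemma 10, $\mathsf{Explore}(s)$ succeeds with probability at least $\exp(-O(s^2\log\log n))=n^{-o(1)}$.

The second phase repeats $\mathsf{Explore}(s)$ enough times to succeed with probability $0.9$. Its cost is $n^{o(1)}$ for fixed $h$ and $\varepsilon$, and hence at most $\sqrt n+C(h,\varepsilon)$. ∎

## 6. Proof of Theorem 2

We first show that a minor-free graph is close to one with small weak coloring numbers in the degree order. The first step of the proof is a form of fractional treedepth-fragility (compare [DS, HLMR]).

**Lemma 11.** For every $h$ there is $c'\ge1$ with the following property. If $G$ is $K_h$-minor-free and $0<\eta\le1/2$, then deleting at most $5\eta m$ edges gives $\operatorname{wcol}_\infty\le\eta^{-c'}$.

*Proof.* Start with the treedepth bound $D=n$. While $D>\eta^{-c''}$, apply Lemma 8 with the elimination order, $W=D$ and $\alpha=\eta/\ln D$. If $c''=c''(h)$ is large enough, the new bound is $\lceil(\eta^{-1}\ln^2D)^c\rceil\le\sqrt D$.

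The values of $\ln D$ used at least halve each time and are all at least $2$. So at most $\eta m$ edges are deleted. We end with an elimination forest with at most $D\le\eta^{-c''}$ levels.

Let $T_v$ consist of $v$ and its descendants. Then $\sum_v\operatorname{vol}(T_v)\le2mD$. Delete the edges at every $v$ with $\deg v<(\eta/D)\operatorname{vol}(T_v)$, at most $2\eta m$ in all.

In the resulting graph, let $C_v=\{x:v\in A_\infty(x)\}$. This set is connected, and $v$ is its largest vertex. If $|C_v|>1$, then $C_v\subseteq T_u$ for some non-isolated $u\in C_v$. Therefore
$$\operatorname{vol}(C_v)\le(D/\eta)\deg u\le(D/\eta)\deg v.$$
The final bound also holds if $C_v=\{v\}$. It follows that
$$\sum_x|A_\infty(x)|\deg x=\sum_v\operatorname{vol}(C_v)\le2mD/\eta.$$
Finally, delete the edges at every $x$ with $|A_\infty(x)|>D/\eta^2$. There are at most $2\eta m$ of them. Take $c'=c''+2$. ∎

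**Lemma 12.** Let $R,W$ be positive integers and $0<\alpha\le1$. With edge samples, a number of queries depending only on $R,W,\alpha$ suffices to distinguish the following cases with probability $0.9$.

- **Yes:** $\operatorname{wcol}_R(G-Z^*)\le W$ for some edge set $Z^*$ with $|Z^*|\le\alpha m/(8R)$.
- **No:** $\operatorname{wcol}_R(G-Z)>2W$ for every edge set $Z$ with $|Z|\le\alpha m$.

*Proof.* We define a random deletion process and show that the expected number of deleted edges separates the two cases. We then estimate that number locally.

A *probe* consists of a center $x\sim\pi$ and $2W$ independent simple random walks in $G$ of length $R$ from $x$, called *legs*. Given an edge set $Z$, a walk *finds* $v$ if it has an initial segment in $G-Z$ that ends at $v$ and has $v$ as its largest vertex.

A probe is *violating* if we can choose one found vertex for each leg so that the chosen vertices are distinct and differ from $x$. Let $p(Z)$ be the probability that a probe is violating. It does not increase as $Z$ grows.

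Put $\theta=\alpha/(16WR)$ and $\lambda=4\theta^{-2WR}/\alpha$. Start with $Z=\emptyset$, and let independent probes arrive as a Poisson process of rate $2m$ during $[0,\lambda]$. When a violating probe arrives, fix $2W$ witnessing segments by a deterministic rule. Choose one of them uniformly and add its edges to $Z$. Write $Z_t$ for the set at time $t$.

**The Yes case.** At most $W$ of the $2W$ segments avoid $Z^*$. So each deletion step adds a new edge of $Z^*$ with conditional probability at least $1/2$. The expected number of steps is thus at most $2|Z^*|$, and
$$\mathbb E|Z_\lambda|\le2R|Z^*|\le\alpha m/4.$$

**The No case.** There are at most $m$ deletion steps. Therefore
$$m\ge\int_0^\lambda2m\,\mathbb E\,p(Z_t)\,dt\ge2m\lambda\,\mathbb E\,p(Z_\lambda).\tag{5}$$
We claim that for every $Z$, deleting at most
$$\alpha m/4+2m\,p(Z)\,\theta^{-2WR}\tag{6}$$
further edges from $G-Z$ gives $\operatorname{wcol}_R\le2W$. By (5), the expectation of (6) at $Z=Z_\lambda$ is at most $\alpha m/2$. So in the No case the claim gives $\mathbb E|Z_\lambda|>\alpha m/2$.

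To prove the claim, call $x$ *bad* if a probe centered at $x$ is violating with probability at least $\theta^{2WR}$. Obtain $G_0$ from $G-Z$ by deleting the edges at bad vertices. This accounts for the second term of (6).

We construct $G_0\supseteq G_1\supseteq\dots\supseteq G_R$ with the following invariant:

> If $v\in A_i^{G_i}(x)$, then an $i$-step random walk from $x$ finds $v$ with probability at least $\theta^i$.

This is trivial for $i=0$. Given $G_{i-1}$, say that a neighbor $y$ of $x$ in $G_{i-1}$ *offers* $v$ to $x$ if $v$ is larger than $x$ and $v\in A_{i-1}^{G_{i-1}}(y)$. Call $v$ *popular* at $x$ if at least $\theta\deg x$ neighbors offer it. Obtain $G_i$ by deleting every edge $xy$ for which $y$ offers $x$ an unpopular vertex. Every $v\in A_i^{G_i}(x)\setminus\{x\}$ is then popular at $x$, which gives the invariant.

Suppose at least $2W\theta\deg x$ neighbors offer $x$ an unpopular vertex. Given any set of fewer than $2W$ unpopular vertices, at least $\theta\deg x$ neighbors offer an unpopular vertex outside that set. So each successive leg of a probe at $x$ finds a new one with conditional probability at least $\theta^i\ge\theta^R$. Then $x$ is bad, and hence isolated in $G_0$, a contradiction.

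Each stage therefore deletes at most $4W\theta m$ edges, and the $R$ stages delete at most $\alpha m/4$. Finally, if $|A_R^{G_R}(x)|>2W$, the invariant shows that $x$ is bad, again a contradiction. This proves the claim.

**Local simulation.** It remains to estimate $\mathbb E|Z_\lambda|/m$ to within $\alpha/8$. We take $O(\alpha^{-2})$ uniform edges $e$ and decide whether $e\in Z_\lambda$, using a fresh process each time. The method follows Nguyen and Onak [NO].

A probe has $b=2WR$ edge positions. By stationarity, probes with a given directed edge in a given position arrive at rate exactly $1$. By reversibility, we can generate such a probe by walking forward and backward from that edge and then adding the other legs.

We can therefore generate all probes containing $e$ without knowing $m$. Run the $2b$ rate-one processes for the possible positions and directions of $e$. Keep a probe only when the prescribed position is its first occurrence of $e$. For consistency, discard new probes that contain a previously processed edge, and reuse the stored probes that contain $e$, together with their random choices.

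To decide whether $e$ is deleted before time $t$, consider each probe containing $e$ that arrives at a time $t'<t$. Recursively decide which of its edges are deleted before $t'$. This determines what the probe does.

Arrival times decrease along the recursion. So the expected number of calls at depth $i$ is at most $(2b^2\lambda)^i/i!$, and the expected total is at most $e^{2b^2\lambda}$. Processing a new edge uses fresh randomness and $O(b^2\lambda)$ expected queries. The expected cost is thus bounded in terms of $R,W,\alpha$. Abort at a large constant multiple of this bound. ∎

**The tester.** Put $\alpha=\varepsilon/5$ and $W(R)=\lceil(40R/\alpha)^{c'}\rceil$. By Lemma 11, an $H$-minor-free graph is a Yes instance of Lemma 12 for $(R,W(R),\alpha)$, for every $R$.

The quantity $r(2W(R),\alpha)$ grows only polylogarithmically in $R$. We can therefore choose $R_1=R_1(h,\varepsilon)$ with $R_1\ge r(2W(R_1),\alpha)$. Let $s=s(2W(R_1),\alpha)$. The tester has two steps.

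1. Run the algorithm of Lemma 12 with $(R_1,W(R_1),\alpha)$ and with $(s,W(s),\alpha)$. Reject if either run answers No.
2. Run $\mathsf{Explore}(s)$ with seeds from $\pi$ a sufficiently large constant number of times. Reject if an $H$-minor appears, and accept otherwise.

An $H$-minor-free graph is accepted with probability at least $0.8$.

Now let $G$ be $\varepsilon$-far. If it is a No instance for either run, it is rejected with probability at least $0.9$. Otherwise, deleting at most $2\alpha m$ edges gives a graph $G'$ with
$$\operatorname{wcol}_{R_1}(G')\le2W(R_1),\qquad\operatorname{wcol}_s(G')\le2W(s).$$
More than $3\alpha m$ further deletions are needed to make $G'$ $H$-minor-free. By Corollary 9 and Lemma 10 with $\kappa=1/2$, each run of $\mathsf{Explore}(s)$ succeeds with probability bounded below in terms of $h$ and $\varepsilon$. So step 2 rejects with probability at least $0.9$.

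**Bounded arboricity.** If $G$ has arboricity at most $a$, then at most $2am/D$ edges have both ends of degree above $D$. To sample uniformly from the other edges, choose uniform $x\in[n]$ and $i\in[D]$. Return the $i$th edge at $x$ if $i\le\deg x\le D$ and $x$ is its smaller end. Otherwise, retry.

The result is within total variation distance $2a/D$ of a uniform edge. For large enough $D=D(a,h,\varepsilon)$, using it in place of edge samples changes the acceptance probability by at most $0.01$.

On a far input, each trial succeeds with probability at least $\varepsilon/(2D)$. Allow a large constant number of trials, and accept if they run out. This can only help on $H$-minor-free inputs, and it happens with probability at most $0.01$ on far inputs. ∎
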